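# Distinct distances from a vertex of a convex polygon: the conjectures of Erdős and Fishburn for large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured in 1946 that some vertex of every convex $n$-gon has at least $\lfloor n/2\rfloor$ distinct distances to the other vertices. We prove this for all sufficiently large $n$. More strongly, the average over the vertices is at least $(n-1)/2$, and we determine the extremal polygons.

## 1. Introduction

Let $P$ be the vertex set of a strictly convex $n$-gon. For $a\in P$, let $D_P(a)$ be the number of distinct distances from $a$ to the other points of $P$, and put $\Sigma(P)=\sum_{a\in P}D_P(a)$.

Erdős [8] conjectured that $\max_a D_P(a)\ge\lfloor n/2\rfloor$, the value for the regular polygon (Problem 982 in [3]). Altman [1] proved the weaker statement that $P$ determines at least $\lfloor n/2\rfloor$ distances in total. The previous lower bounds for $\max_aD_P(a)$ are:

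| Bound | Source |
|---|---|
| $\lceil n/3\rceil$ | Moser [14] |
| $\lfloor n/3\rfloor+1$ for $n\ge4$ | Erdős and Fishburn [9] |
| $\lceil(13n-6)/36\rceil$ | Dumitrescu [5] |
| $(13/36+1/22701)n-O(1)$ | Nivasch, Pach, Pinchasi and Zerbib [15] |

To my knowledge the last is the best known. Its authors also showed that their method, which bounds the total number of isosceles triangles, cannot pass $5n/12$. Recent results on pinned distances in arbitrary sets [16] and on isosceles-free sets [17] do not improve it. A stronger conjecture, attributed to Fishburn (see Problem 93 in [3]), is that $\Sigma(P)\ge\binom n2$.

An *alternating polygon* is a set similar to
$$A_{m,\rho}=\{e^{2\pi \mathrm i k/m}:k\in\mathbb Z\}\cup\{\rho e^{\pi \mathrm i(2k+1)/m}:k\in\mathbb Z\},\qquad 1<\rho<1/\cos(\pi/m).$$

**Theorem 1.** *There is an $n_0$ such that every convex $n$-gon with $n\ge n_0$ satisfies*
$$\Sigma(P)\ge\binom n2 .$$
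*In particular, some vertex has at least $\lfloor n/2\rfloor$ distinct distances to the others. For each $n\ge n_0$, exactly one polygon up to similarity has $\Sigma(P)=\binom n2$. It is regular if $n$ is odd and alternating if $n$ is even.*

**Theorem 2.** *If $n\to\infty$ and $\Sigma(P)\le(\frac12+o(1))n^2$, then $P$ differs in $o(n)$ points from a regular or alternating polygon.*

I do not compute $n_0$, so the conjectures are not settled here for small $n$.

**Method.** The starting point is the dichotomy of Lund and Petridis [11], who built on [12]. Either the perpendicular-bisector count of isosceles triangles can be improved, or composing symmetries puts many points on a circle. We prove a version that is precise enough to give the sharp constant (Theorem 3). One new curve appears, the limaçon.

The use of nearby points is the proximity method, as in [18, 10]. Composing rich maps and extracting a group are ideas of Elekes [6] and Elekes–Szabó [7]. Here the group is obtained by linear algebra.

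**Quoted results.** Besides the theorems of Bézout and Kővári–Sós–Turán, we use three facts.

* **(F1)** [13] The number of connected components of a real algebraic set is bounded in terms of the number of variables and the maximum degree of its equations.
* **(F2)** [4] An infinite real algebraic subgroup of $GL_d(\mathbb R)$ contains a subgroup $\{e^{sX}:s\in\mathbb R\}$ with $X\neq0$, where $X$ is nilpotent, or is diagonalizable over $\mathbb C$ with all eigenvalues in $\mathbb Z$ or all in $\mathrm i\mathbb Z$. (Jordan decomposition gives a unipotent subgroup or a torus, and a nontrivial real torus contains a one-dimensional real torus.)
* **(F3)** [2] A complex Laurent polynomial $f(x,y)$ of bounded degree has $O(1)$ zeros with both coordinates roots of unity, unless it has a factor $x^ky^l-\omega$ with $(k,l)\ne(0,0)$ and $\omega$ a root of unity.

## 2. Conventions and the structure theorem

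We identify the plane with $\mathbb C$. We work with a sequence of convex $n$-gons with $n\to\infty$, and pass to subsequences freely. Implied constants do not depend on $n$. A set is *dense* if it has $\Omega(n^2)$ elements.

Label $P$ counterclockwise as $p_1,\dots,p_n$, with $p_{n+1}=p_1$, so that $\theta(p_i)=\arg(p_{i+1}-p_i)\in[0,2\pi)$ increases. A *triple* is an element $(a,b,c)\in P^3$ with $b\ne c$ and $|a-b|=|a-c|$. Its *apex* is $a$. Convexity gives two facts.

* **(C1)** A half-plane meets $P$ in a cyclic interval, and a line contains at most two points of $P$. So each pair $(b,c)$ has at most two apexes.
* **(C2)** A nonzero vector is a difference of points of $P$ in at most two ways. Indeed, the length of a chord in a given direction is a concave function of its position, so three equal parallel chords would force three collinear vertices.

A *curve* means the image of the unit circle under a map
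$$\Lambda(\zeta)=o+\alpha\zeta+\beta\zeta^2,\qquad\alpha\ne0 .$$
It is a circle if $\beta=0$ and a *limaçon* otherwise.

The complexified map $\zeta\mapsto(\Lambda(\zeta),\bar o+\bar\alpha\zeta^{-1}+\bar\beta\zeta^{-2})$ identifies at most one pair of parameters, whose image we call the *node*. So it is birational onto an irreducible algebraic curve of degree at most 4. Comparing poles and coefficients shows that this algebraic curve determines $\Lambda$ up to a rotation of $\zeta$. Hence distinct curves share at most 16 points.

For $|\zeta|=|\zeta'|=1$, the quantity $|\Lambda(\zeta)-(o-\beta\zeta\zeta')|=|\alpha+\beta(\zeta+\zeta')|$ is symmetric in $\zeta,\zeta'$. So a limaçon carries the isosceles triangles
$$(a,b,c)=\big(o-\beta\zeta\zeta',\ \Lambda(\zeta),\ \Lambda(\zeta')\big).\tag{1}$$
A triple is *special* for a limaçon if it has the form (1). It is *special* for a circle if $b,c$ lie on the circle and $a$ is not the centre. In both cases $(a,b)$ determines $c$, unless $b$ is the node.

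A family $T$ of triples is *tame* if:

* each pair $(a,b)$ extends to $O(1)$ triples of $T$; and
* there is an enumeration $q_1,\dots,q_n$ of $P$ such that, for every $b$, the set $\{(i,j):(p_i,b,q_j)\in T\}$ lies on a lattice path of length $O(n)$.

Subfamilies of tame families are tame. To check the second condition, it suffices to cover the set by $O(1)$ graphs of integer functions of total variation $O(n)$.

**Theorem 3.** *Every dense tame family contains, along a subsequence, a dense family of triples that are special for a single curve.*

This is proved in Sections 3–6. Theorems 1 and 2 are deduced in Sections 7–9.

## 3. Tame families

Put $\eta=\pi/18$. An ordered pair $(a,c)$ of distinct vertices is *normal* if $\arg(a-c)$ is within $\eta$ of the inward normal direction $\theta(c)+\pi/2$.

**Lemma 4.** *The triples $(a,b,c)$ with $(a,c)$ not normal form a tame family.*

*Proof.* Take $q_j=p_j$. Split the indices into $O(1)$ intervals, on each of which $\theta$ is within $\eta/2$ of a fixed direction. Fix one interval, and let $\mathcal C$ be the open convex cone of half-angle $\pi/2-\eta/2$ about that direction. If $(a,p_j)$ is not normal, then $p_j-a\in\pm\mathcal C$. We treat $+\mathcal C$. The other case follows by reversing the order.

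The edge vectors in the interval lie in $\mathcal C$ and have positive inner product with every vector of $\mathcal C$. So $p_j-a\in\mathcal C$ implies $p_{j+1}-a\in\mathcal C$ and $|p_{j+1}-a|>|p_j-a|$. This gives the first condition.

Now fix $b$. The sets
$$W_j=\{a\in P:\ p_j-a\in\mathcal C,\ |p_j-a|\ge|b-a|\}$$
increase with $j$. Each is cut out by at most three half-planes, so it is a union of $O(1)$ intervals. Hence $f(i)=\#\{j:p_i\in W_j\}$ has total variation $O(n)$. If $(p_i,b,p_j)$ is a triple with $p_j-p_i\in\mathcal C$, then $j$ is the first index with $p_i\in W_j$. Thus $j=j_{\max}+1-f(i)$. ∎

**Lemma 5.** *Let $K$ be a curve. The triples $(a,b,c)$ with $c\in K$, excluding those for which $K$ is a circle centred at $a$, form a tame family.*

*Proof.* The first condition holds because distinct curves share $O(1)$ points.

Enumerate $P\cap K$ first, in order of the parameter. Fix $b$, and let $L_j(z)=|z-q_j|^2-|z-b|^2$, an affine function of $z$. Restrict $i$ to one of the four intervals on which $\theta(p_i)$ lies in a given quadrant. Give $i$ the *type*
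$$\big(\operatorname{sgn}L_j(p_i),\ \operatorname{sgn}(L_j(p_{i+1})-L_j(p_i))\big).$$

Suppose $q_j\ne b$. The second sign is monotone in $i$ and vanishes at most once. Where it is constant, $L_j(p_i)$ is strictly monotone. So each type occupies an interval, and an index with $L_j(p_i)=0$ is alone in its type. Such an index equals $i_{\min}$ plus the total size of some subset of the nine types.

For fixed $i$, both signs are signs of trigonometric polynomials of degree at most 2 in the parameter of $q_j$. They therefore change $O(1)$ times as $q_j$ runs along $K$. So each of the $2^9$ possible total sizes has total variation $O(n)$ as a function of $j$. ∎

**Lemma 6.** *Let $T$ be dense and tame, and let $k$ be fixed. There are distinct integers $\alpha_1=0,\alpha_2,\dots,\alpha_k$ and distinct integers $\gamma_1=0,\gamma_2,\dots,\gamma_k$ such that, for a dense set of $(i,b,j)$, all $k$ triples $(p_{i+\alpha_l},b,q_{j+\gamma_l})$ lie in $T$.*

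*Proof.* For each $b$, the corresponding lattice set has $O(1)$ points in each row and column. Keep a constant fraction of them, with no two in the same row or column. Order these along the path and cut them into consecutive groups of $k$.

Over all $b$ there are $\Omega(n^2)$ groups, and their diameters sum to $O(n^2)$. So half of the groups have diameter $O(1)$. A constant fraction of those are translates of one pattern. ∎

## 4. Composing symmetries

**Lemma 7.** *Let $T$ be a dense family of triples. Suppose that each apex $a$ has an isometry $g_a$ fixing $a$ such that $g_ab=c$ for all $(a,b,c)\in T$. Then a dense subfamily of $T$ is special for one circle.*

When the $g_a$ are reflections, the bisector energy is $\Omega(n^3)$, which is the situation of [11]. We also need rotations.

*Proof.* For fixed $\delta>0$, call an isometry *rich* if it maps at least $\delta n$ points of $P$ into $P$. We use two bounds.

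(a) *There are $O(n)$ rich isometries.* Let $m(a,r)$ be the number of points at distance $r>0$ from $a$. By Cauchy–Schwarz and (C1), the number of quadruples with $|p-q|=|p'-q'|>0$ is at most $n\sum_{a,r}m(a,r)^2\le3n^3$. Each quadruple is realized by two isometries, and a rich isometry realizes $\Omega(n^2)$ quadruples.

(b) *There are $O(1)$ rich isometries with a given linear part $L$.* By (C2), at most $2n^2$ quadruples satisfy $p'-q'=L(p-q)\ne0$, and each is realized by one such isometry.

Each apex lies in at most $n$ triples of $T$, and a nonidentity isometry fixes at most two points of $P$. So there is a set $S$ of $\Omega(n)$ distinct isometries $g=g_a$, all of the same orientation, for which $B_g=\{b:(a,b,gb)\in T\}$ has size $\Omega(n)$.

Apply Cauchy–Schwarz to the sets $B_g\times gB_g\subset P^2$. For $\Omega(n^2)$ pairs $g\neq g'$, both $B_g\cap B_{g'}$ and $gB_g\cap g'B_{g'}$ have size $\Omega(n)$. For these pairs, both $g^{-1}g'$ and $g'g^{-1}$ are rich, with a suitable $\delta$.

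By (a), some direct isometry $h\ne\mathrm{id}$ equals $g^{-1}g'$ for $\Omega(n)$ of these pairs. The maps $g'g^{-1}=ghg^{-1}$ all have the same linear part. By (b), $ghg^{-1}$ equals one fixed map $h'$ for $\Omega(n)$ elements $g\in S$.

If $h$ were a translation, these $g$ would have the same linear part, contradicting (b). So $h,h'$ are rotations with centres $o,o'$, and $go=o'$. The $\Omega(n)$ corresponding apexes are equidistant from $o$ and $o'$, so $o=o'$ by (C1).

Thus $|b-o|=|c-o|$ for a dense subfamily of $T$. The circles about $o$ with fewer than $\varepsilon n$ points carry at most $2\varepsilon n^2$ triples, and there are at most $1/\varepsilon$ other circles about $o$. Take $\varepsilon$ small and choose the most popular of the latter. Finally discard the at most $n$ triples with apex $o$. ∎

## 5. A functional equation

**Lemma 8.** *Let $b,c:\mathbb R\to\mathbb C$ both lie in one of the rings $\mathbb C[s]$, $\mathbb C[e^{\pm s}]$, $\mathbb C[e^{\pm\mathrm is}]$. Let $a$ be a $\mathbb C$-valued real-analytic germ at $0$. Suppose that $a$ and $b$ are nonconstant and that*
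$$|b(s)-a(u)|=|c(s+u)-a(u)|\tag{2}$$
*for all $s$ and all small $u$. Then one of the following holds.*

1. *$b(\mathbb R)=c(\mathbb R)$ is a line or a circle.*
2. *$b(\mathbb R)=c(\mathbb R)$ is a limaçon, and $(a(0),b(0),c(0))$ has the form (1).*
3. *$c(0)-a(0)=\omega(b(0)-a(0))$ with $|\omega|=1$, where $\omega$ is one of at most two numbers determined by the germ $a$.*
4. *$c(0)-a(0)=\omega(b(0)-a(0))$ with $|\omega|=1$, and $b'(0)=(\bar\omega-1)a'(0)$.*

*Proof.* By (2), $\big||b(s)|-|c(s+u)|\big|\le2|a(u)|$. So $|c(s+u)|-|c(s)|$ is bounded in $s$, and $b,c$ grow at most linearly. This excludes $\mathbb C[e^{\pm s}]$.

**Polynomials.** Here $b=b_0+\beta s$ and $c=c_0+\gamma s$ with $|\beta|=|\gamma|\ne0$. By (2) and analyticity, $u+(c_0-a)/\gamma$ is identically equal to $(b_0-a)/\beta$ or to its conjugate.

In the first case, put $\omega=\gamma/\beta$. Evaluating and differentiating at $0$ gives outcome 4.

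In the second case, differentiation gives $a'/\gamma-\overline{a'/\beta}=1$. The two terms have equal modulus, which forces $\beta=-\gamma$. Taking imaginary parts in the undifferentiated identity then gives $b_0-c_0\in\mathbb R\gamma$. This is outcome 1.

**Trigonometric polynomials.** Let $b_k,c_k,B_k,C_k$ be the Fourier coefficients of $b,c,|b|^2,|c|^2$, and put $w=e^{\mathrm iu}$. Then (2) says that, for all $k$,
$$B_k-\bar a\,b_k-a\,\overline{b_{-k}}=w^k\big(C_k-\bar a\,c_k-a\,\overline{c_{-k}}\big).\tag{3}$$

*Case A: $a$ takes values in a line.* After a direct isometry, $a$ is real. Write $b=x+\mathrm iy$ with $x,y$ real, so that the left side of (3) is $B_k-2ax_k$.

If the two sides are not identically zero for some $k>0$, then $w^k$ is a Möbius function of $a$. Distinct positive powers of $w$ are not Möbius functions of each other, and $b$ is nonconstant. So this happens for exactly one value $k=N$. Taking moduli shows that the $N$th coefficients of $\operatorname{Re}b$ and $\operatorname{Re}c$ have equal modulus. They are nonzero because $w^N$ is nonconstant.

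Now $y^2=|b|^2-x^2$ has period $2\pi/N$, degree $2N$ and top coefficient $-x_N^2$. So $y$ has degree $N$ and $y_N=\pm\mathrm ix_N$. Also $y(s+2\pi/N)=\pm y(s)$, and the sign is $+$ because $y_N\neq0$. The same reasoning applies to $c$. Hence
$$b=o+\beta e^{\mathrm iks},\qquad c=o'+\gamma e^{\pm\mathrm iks},\qquad |k|=N,\quad|\beta|=|\gamma| .$$
The constant coefficient in (3) gives $o'\in\{o,\bar o\}$. If $o'=o$ we have outcome 1, so suppose $o'=\bar o\ne o$.

With the minus sign, (3) reads $\beta(\bar o-a)=\bar\gamma(\bar o-a)w^k$, which is impossible. With the plus sign it reads
$$\frac{\bar o-a}{o-a}=\frac\gamma\beta\,w^k .$$
This gives the relation in outcome 3, with $\omega=\gamma/\beta=(\bar o-a(0))/(o-a(0))$. Logarithmic differentiation shows that $a'$ is a nonzero constant multiple of $(a-o)(a-\bar o)$. So the germ $a$ determines $\{o,\bar o\}$, and outcome 3 holds.

*Case B: $a$ does not take values in a line.* Then $1,a,\bar a$ are linearly independent. Taking $k=0$ gives $b_0=c_0$ and $B_0=C_0$. Translate so that $b_0=c_0=0$.

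Call $b$ *positive*, *negative* or *two-sided* according to the signs of its frequencies, and likewise $c$. Let $N$ be the largest $k$ for which the sides of (3) are nonzero. At $k=N$, the left side is $-\bar ab_N$, $-a\overline{b_{-N}}$ or $B_N$ in these three cases respectively. In the two-sided case, all frequencies of $b$ lie in $(-N,N)$.

Since $w^N$ is nonconstant, $b$ and $c$ are of different kinds. We may use the symmetries $(s,u)\mapsto(-s,-u)$ and $(b,c,u)\mapsto(c,b,-u)$.

Suppose $b$ is two-sided and $c$ is positive. Then $\bar a=\kappa w^{-N}$ with $\kappa\neq0$. Take $k>0$ with $b_k\ne0$. The left side of (3) contains $w^{-N}$, while the right side contains only $w^k$ and $w^{k-N}$. This is impossible.

So we may assume that $b$ is positive and $c$ is negative. Put $d_k=\overline{c_{-k}}$ and $\lambda=d_N/b_N$. Then (3) gives $\bar a=\lambda w^Na$, so $|\lambda|=1$, and
$$a\,(d_kw^k-\lambda b_kw^N)=C_kw^k-B_k\qquad(0<k<N).\tag{4}$$
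If $b_k=d_k=0$ for all $0<k<N$, we have outcome 1.

Otherwise fix $0<k<N$ with $(b_k,d_k)\ne(0,0)$. Then $a$ is a rational function of $w$. Say it behaves like $w^e$ at $0$ and like $w^{e'}$ at $\infty$. The identity $\bar a=\lambda w^Na$ gives $e+e'=-N$.

The lowest and highest exponents of the bracket in (4) are $(k,k)$, $(k,N)$ or $(N,N)$. Those of the right side are $(0,0)$, $(0,k)$ or $(k,k)$. The condition $e+e'=-N$ leaves three combinations:

* $(k,N)$ with $(0,k)$;
* $(k,k)$ with $(0,0)$, and $N=2k$;
* $(N,N)$ with $(k,k)$, and $N=2k$.

In each of them $e=-k$, so $k$ is unique. Therefore $B_{N-k}=b_N\overline{b_k}$ and $C_{N-k}=d_N\overline{d_k}$, and these are not both zero. Equation (4) at the index $N-k$ now forces $N-k=k$.

Rescale time so that $k=1$ and $N=2$. From $B_0=C_0$ we get $|b_1|=|d_1|\neq0$. Put $\tau=\overline{d_1}/b_1=\overline{b_1}/d_1$. Then (4) becomes
$$aw(d_1-\lambda b_1w)=d_2\overline{d_1}w-b_2\overline{b_1}=-b_2\tau(d_1-\lambda b_1w).$$
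So $a=-b_2\tau/w$, and $\bar a=\lambda w^2a$ gives $c_{-2}=b_2\tau^2$. With $\Lambda(\zeta)=b_1\zeta+b_2\zeta^2$, we have
$$b(s)=\Lambda(e^{\mathrm is}),\qquad c(s)=\Lambda(\tau e^{-\mathrm is}),\qquad a(0)=-b_2\tau .$$
This is outcome 2. ∎

## 6. Proof of Theorem 3

**Lemma 9.** *Let $E\subset[n]^2$ be a dense bipartite graph whose vertices carry real vectors $x_i$ and $y_j$ of bounded dimension. There are $I,J$ such that the graph $E\cap(I\times J)$ is dense, has no isolated vertices, and satisfies the following.*

* **(R1)** *A polynomial of degree at most 3 that vanishes at $x_i$ for $\Omega(n)$ indices $i\in I$ does so for all $i\in I$. The same holds for the $y_j$, $j\in J$.*
* **(R2)** *A polynomial of degree at most 3 in each of $x,y$ that vanishes at $(x_i,y_j)$ on a dense subset of $I\times J$ does so on all of $I\times J$.*

*Proof.* Let $r(I)$ be the dimension of the space of functions $i\mapsto f(x_i)$ on $I$ with $\deg f\le3$. Define $r(J)$ similarly. Over all subsequences and all choices with $E\cap(I\times J)$ dense, minimize the bounded integer $r(I)+r(J)$. After repeatedly deleting vertices of small degree, all degrees are $\Omega(n)$.

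If (R1) failed, restricting to the zero set would lower $r$ and keep the graph dense. To get (R2), apply (R1) in each variable in turn. ∎

Let $T$ be dense and tame.

**Step 1: linearization.** For $z=x+\mathrm iy$, put $\hat z=(x,y,x^2+y^2)^{\mathsf T}$ and $\nu(z)=(-2x,-2y,1)$. Let $\Pi$ be the paraboloid consisting of all $\hat z$. Then
$$|a-b|=|a-c|\iff\nu(a)(\hat b-\hat c)=0 .$$
The vectors $\nu(a)$ of any three vertices are linearly independent.

Apply Lemma 6 with $k=3$, and write $a_{l,i}=p_{i+\alpha_l}$ and $c_{l,j}=q_{j+\gamma_l}$. The three equations $\nu(a_{l,i})\hat b=\nu(a_{l,i})\hat c_{l,j}$ determine $b=b_{ij}$. We obtain a dense graph $E$, on which $(a_{l,i},b_{ij},c_{l,j})\in T$ for $l=1,2,3$ and
$$\hat b_{ij}=U_iv_j,\qquad U_i\in\mathbb R^{3\times d},\quad v_j\in\mathbb R^d.\tag{5}$$
Initially $d=9$ and $v_j=(\hat c_{1,j},\hat c_{2,j},\hat c_{3,j})$.

Pass to a dense subgraph and a representation (5) with $d$ as small as possible. Apply Lemma 9 with $x_i=(U_i,(a_{l,i})_l)$ and $y_j=(v_j,(\hat c_{l,j})_l)$, and replace $E$ by $E\cap(I\times J)$. Minimality of $d$ and (R1) give:

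**(S)** The vectors $v_j$, over any $\Omega(n)$ indices in $J$, span $\mathbb R^d$. So do the rows of the $U_i$, over any $\Omega(n)$ indices in $I$.

By (R2), on all of $I\times J$ we have $U_iv_j\in\Pi$ and $\nu(a_{l,i})(U_iv_j-\hat c_{l,j})=0$. Using three values of $i$, we get $\hat c_{l,j}=\Gamma_lv_j$ for a matrix $\Gamma_l$ independent of $j$. By (S),
$$\nu(a_{l,i})(U_i-\Gamma_l)=0\qquad(i\in I).\tag{6}$$

Suppose that for some $l$, on a dense subgraph, an isometry that depends only on $i$ and fixes $a_{l,i}$ maps $b_{ij}$ to $c_{l,j}$. Call this the *rigid case*. In this case Lemma 7 finishes the proof.

By (6), $U_i-\Gamma_l$ has rank at most 2. It is nonzero because $b_{ij}\ne c_{l,j}$. If its rank is 1, the bisector of $b_{ij}$ and $c_{l,j}$ is $\{z:\nu(z)(U_i-\Gamma_l)=0\}$, which depends only on $i$. A dense set of such edges gives the rigid case, by reflecting in this line. So we may assume that the rank is 2 for all edges and all $l$.

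**Step 2: an infinite group.** Let $\mathcal I$ be the space of polynomials of degree at most 3 that vanish at all $U_i$, $i\in I$. Define $\mathcal J$ in the same way for the $v_j$. Put
$$G=\{g\in GL_d(\mathbb R):\ f(Ug)\in\mathcal I\text{ for all }f\in\mathcal I,\quad f(gv)\in\mathcal J\text{ for all }f\in\mathcal J\}.$$
This is a real algebraic group, defined by equations of bounded degree. By (F1), it has fewer than $k_0$ components, for an absolute constant $k_0$. We find $k_0$ distinct elements of $G$, which shows that $G$ is infinite.

Apply Lemma 6 with $k=k_0$ to $\{(p_i,b_{ij},q_j):(i,j)\in E\}$. We get offsets $\sigma_t,\tau_t$ and a dense set of $(i,j)$ such that, for all $t\le k_0$, the pair $(i+\sigma_t,j+\tau_t)$ lies in $E$ and
$$U_{i+\sigma_t}v_{j+\tau_t}=U_iv_j.\tag{7}$$
Apply Lemma 9 again, to the shifted data. Then (7) holds on a full product $I^*\times J^*$ of sets of size $\Omega(n)$, with $I^*+\sigma_t\subset I$ and $J^*+\tau_t\subset J$.

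By (S), we can choose $d$ independent rows among the $U_{i+\sigma_t}$ and solve (7). This gives a matrix $g_t$ with $v_{j+\tau_t}=g_tv_j$ for all $j\in J^*$. By (S) again, $g_t$ is invertible and $U_{i+\sigma_t}g_t=U_i$ for all $i\in I^*$.

If $f\in\mathcal J$, then $f(g_tv)$ vanishes at $v_j$ for all $j\in J^*$, so it lies in $\mathcal J$ by (R1). If $f\in\mathcal I$, then $f(Ug_t)$ vanishes at $U_{i+\sigma_t}$ for all $i\in I^*$, so it lies in $\mathcal I$. Thus $g_t\in G$. The $g_t$ are distinct because the points $\Gamma_1g_tv_j=\hat q_{j+\tau_t}$ are distinct.

**Step 3: moving the triples.** Take $e^{sX}\in G$ as in (F2). Membership of $\Pi$ is a quadratic condition, and having rank at most 2 is a cubic one. So, for all $s$,
$$U_ie^{sX}v_j\in\Pi,\qquad\Gamma_le^{sX}v_j\in\Pi,\qquad\operatorname{rank}(U_ie^{-sX}-\Gamma_l)\le2 .$$
For an edge $(i,j)$, define $b(s)$ and $c_l(s)$ by
$$\hat b(s)=U_ie^{sX}v_j,\qquad\hat c_l(s)=\Gamma_le^{sX}v_j .$$
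These functions lie in one of the rings of Lemma 8, and $c_l(\cdot)$ depends only on $j$.

For small $u$, the matrix $U_ie^{-uX}-\Gamma_l$ has rank exactly 2. By (6), its left kernel is spanned by $\nu(a_l(u))$ for an analytic germ $a_l$ with $a_l(0)=a_{l,i}$. This germ depends only on $i$. Multiplying the matrix by $e^{(s+u)X}v_j$ shows that $a_l,b,c_l$ satisfy (2).

By (S) and (R2), $U_iXv_j\ne0$ for all but $o(n^2)$ edges. We keep only these edges, so $b'(0)\neq0$. If $a_l$ is constant, then (2) shows that $b(\mathbb R)$ lies on a circle centred at $a_{l,i}$. This can happen for at most one $l$. After relabelling and passing to a dense subgraph, $a_1$ and $a_2$ are nonconstant, and for each $l\in\{1,2\}$ the same outcome of Lemma 8 holds on all edges.

**Step 4: the outcomes.** Suppose outcome 1 or 2 holds for some $l$. Then $K_j=c_l(\mathbb R)$ contains $b_{ij}$ for every neighbour $i$ of $j$. By (C1), each value of $b_{ij}$ arises from at most two $i$. After discarding indices $j$ of small degree, each $K_j$ contains $\Omega(n)$ points of $P$, so it is not a line. Only $O(1)$ curves contain that many points. One of them is therefore $K_j$ for a dense set of edges. The corresponding triples are special for it, apart from $O(n)$ whose apex is its centre. This proves the theorem in this case.

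Outcome 3 gives the rigid case: for each $i$, choose the more popular value of $\omega$.

Finally suppose that outcome 4 holds for $l=1,2$, with multipliers $\omega_1,\omega_2$. The nonzero number $b'(0)$ lies on both circles through $0$ with centres $-a_1'(0)$ and $-a_2'(0)$. If the centres differ, then $b'(0)$, and hence $\omega_1$, is determined by $i$. A dense set of such edges gives the rigid case.

On the remaining edges $\omega_1=\omega_2$. Put $\Delta_i=a_{2,i}-a_{1,i}$ and $\Delta'_j=c_{2,j}-c_{1,j}$, both nonzero. Then $\Delta'_j=(1-\omega_1)\Delta_i$, so $\Delta'_j$ lies on the circle through $0$ centred at $\Delta_i$. Two such circles share at most one nonzero point. By (C2), these edges contain no $K_{3,3}$, so by Kővári–Sós–Turán they are not dense. ∎

## 7. Counting distances

List the curves containing at least $n^{2/3}$ points of $P$ as $K_1,K_2,\dots$, with $n_r=|P\cap K_r|$ nonincreasing. Two curves share at most 16 points, so there are $O(n^{1/3})$ of them and $\sum_r n_r\le n+o(n)$. Let $S_r$ be the number of triples special for $K_r$. Then $S_r\le nn_r+O(n)$. Beyond the end of the list, put $n_r=S_r=0$.

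**Proposition 10.** *Fix $M$. Let $Y$ be the set of vertices on none of $K_1,\dots,K_M$, and let $y=|Y|$. Then*
$$\Sigma(P)\ge\frac{n^2}2+\frac12\sum_{r\le M}(nn_r-S_r)+\frac{ny}{72}-\frac{n^2}M-o(n^2).\tag{8}$$

*Proof.* Call a point *exceptional* if it is a node or centre of one of $K_1,\dots,K_M$, or lies on two of them. There are $O(1)$ such points. We ignore them, both as apexes and as endpoints, at a cost of $O(n)$. Call a triple $(a,b,c)$ *good* if either

* it is special for some $K_r$ with $r\le M$, or
* $b,c\in Y$, and both $(a,b)$ and $(a,c)$ are normal.

Up to swapping $b$ and $c$, every other triple lies in one of the at most $M+1$ tame families given by Lemmas 4 and 5. By Theorem 3, all but $o(n^2)$ of these triples are special for some $K_r$ with $r>M$. So their number is at most
$$2\sum_{r>M}n_r^2+o(n^2)\le 2n^2/M+o(n^2).$$

For each apex $a$, form a graph on $P\setminus\{a\}$ by joining $b$ and $c$ when $(a,b,c)$ is good. If we joined the pairs from all triples, there would be $D_P(a)$ components. Adding an edge destroys at most one component, and each edge corresponds to two triples. So $\Sigma(P)$ is at least the total number of components of these graphs, minus $n^2/M+o(n^2)$.

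On $K_r$ each graph is a matching. So $K_r$ contributes at least $nn_r-S_r/2-O(n)$ components in total. It remains to show that $Y$ contributes at least $ny/2+ny/72-O(n)$.

The components in $Y$ are cliques, and $b$ is isolated if $(a,b)$ is not normal. Let $A$ be the number of non-normal pairs in $P\times Y$. Let $Z$ be the total number of edges within $Y$, over all apexes. Every integer $m\geq 1$ satisfies $1\ge\frac23m-\frac13\binom m2$, with a surplus of $\frac13$ when $m=1$. So $Y$ contributes at least
$$\tfrac23ny+\tfrac13(A-Z)-O(n).\tag{9}$$
By (C1), $Z\le y^2/2+Z_2$, where $Z_2$ counts the pairs $\{b,c\}\subset Y$ that are edges for two apexes $a,a'$.

For such a pair, the bisector meets $\operatorname{conv}P$ in the segment $aa'$. This segment therefore contains the midpoint of $bc$. Both $a-b$ and $a'-b$ are within $\eta$ of the inward normal at $b$, so $c-b$ is too. The same holds with $b$ and $c$ exchanged. Hence $\theta(b)-\theta(c)$ is within $2\eta=\pi/9$ of $\pi$, modulo $2\pi$.

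Cut the circle of directions into six equal sectors, rotated at random. Each pair counted by $Z_2$ has its $\theta$-values in opposite sectors with probability at least $2/3$. So for some rotation, with $y_1,\dots,y_6$ points of $Y$ in the sectors,
$$Z_2\le\tfrac32(y_1y_4+y_2y_5+y_3y_6)\le\tfrac34\sum_t y_t^2 .$$
A chord between two vertices in one sector is parallel to a direction in that sector. Such a pair is not normal in either order, so $A\ge\sum y_t^2-O(n)$. Thus
$$A-Z_2\ge\tfrac14\sum_t y_t^2-O(n)\ge y^2/24-O(n).$$
Up to $O(n)$, (9) is therefore at least $\frac23ny-\frac{11}{72}y^2\ge\frac12ny+\frac1{72}ny$. ∎

Letting $M\to\infty$ already gives $\Sigma(P)\ge(\frac12-o(1))n^2$.

## 8. Proof of Theorem 2

It suffices to prove the conclusion along a subsequence of any given sequence. We may assume that $n_r/n\to x_r$ for every $r$. Letting $M\to\infty$ in (8) gives
$$\sum_r x_r=1,\qquad S_r=nn_r-o(n^2)\quad\text{for each fixed }r .$$

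**Each rich curve carries a regular polygon.** Fix $r$ with $x_r>0$. If $K_r$ were a limaçon, the apexes in (1) would lie on a circle, which meets $K_r$ in $O(1)$ points. Then $S_r\le(n-n_r)n_r+O(n)$, a contradiction. So $K_r$ is a circle.

Let $o$ be its centre, let $Q=P\cap K_r$, and let $\sigma_a$ be the reflection in the line $oa$. Special triples have $c=\sigma_ab$. So there are $\varepsilon\to0$ and $P'\subset P$ of size $n-o(n)$ such that $|\sigma_aQ\setminus Q|\le\varepsilon|Q|/2$ for all $a\in P'$.

Let $H_t$ be the set of rotations $h$ about $o$ with $|hQ\setminus Q|\le t|Q|$. These sets are closed under inversion, and $H_tH_t\subset H_{2t}$. All products $\sigma_a\sigma_{a'}$ with $a,a'\in P'$ lie in $H_\varepsilon$, so $|H_\varepsilon|\ge n/2-o(n)$ by (C1). Since $\sum_h|hQ\cap Q|=|Q|^2$, we also have $|H_{4\varepsilon}|\le n+o(n)$. Hence $F=H_\varepsilon$ or $F=H_{2\varepsilon}$ satisfies $|FF|<\frac32|F|$.

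A classical argument of Freiman shows that $H=FF$ is a group. Indeed, each $h\in H$ satisfies $|hF\cap F|\ge2|F|-|FF|>|F|/2$. So $hF$ meets $h'F$ for all $h,h'\in H$, which gives $h^{-1}h'\in H$.

We have $H_\varepsilon\subset H\subset H_{4\varepsilon}$. Put $m=|H|\ge n/2-o(n)$. The first inclusion shows that $P'$ lies on $2m$ equally spaced rays from $o$. These rays meet $K_r$ in two $H$-orbits. If one of these orbits contains $q$ points of $Q$, then averaging $|hQ\setminus Q|$ over $H$ gives $q(1-q/m)=o(n)$. So $Q$ differs in $o(n)$ points from a regular polygon $R_r$ with $m$ or $2m$ vertices. In particular $x_r\ge\frac12$.

If $x_1=1$, we are done. Otherwise $x_1=x_2=\frac12$.

**Two circles.** Relabel so that $K_1$ has radius at least that of $K_2$, and normalize $R_1$ to be the set of $m$th roots of unity. Here $m\sim n/2$, and all but $o(n)$ points of $P$ have argument in $(\pi/m)\mathbb Z$. Write $R_2=\{o+\kappa x:x^{m'}=1\}$, with $0<|\kappa|\le1$ and $m'\sim n/2$.

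The disc $|z|\le\frac12$ lies in the interior of $\operatorname{conv}P$. So it contains no vertex, and each ray from $0$ contains at most one vertex. If $|o|=|\kappa|$, a positive proportion of $R_2$ would lie in this disc. Hence $|o|\neq|\kappa|$.

For $\Omega(n)$ roots of unity $x$, the number $y=(o+\kappa x)/\overline{(o+\kappa x)}$ is also a root of unity, and
$$x(o+\kappa x)-y(\bar ox+\bar\kappa)=0 .$$
If $o\ne0$, this polynomial is irreducible and has four terms, contradicting (F3). So $o=0$.

Consequently, all but $o(n)$ vertices of $R_2$ lie on the $m$ rays midway between the vertices of $R_1$. Two consecutive vertices do, so $m'$ divides $m$. Thus $m'=m$, and all of $R_2$ lies on these rays. Finally, $P$ contains four consecutive points of $R_1\cup R_2$. Convexity then forces the ratio of the larger radius to the smaller to be less than $1/\cos(\pi/m)$. So $R_1\cup R_2$ is an alternating polygon. ∎

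## 9. Proof of Theorem 1

**The model polygons.** A regular $N$-gon has $\Sigma=N\lfloor N/2\rfloor$. This is at least $\binom N2$, with equality exactly when $N$ is odd.

Now take $A_{m,\rho}$ with $m$ large, and put $\delta=\pi/m$. Number its vertices cyclically from any vertex $z_0$. Put $r_k=|z_k|$ and $s_k=|z_k-z_0|^2$. By symmetry, the squared distances from $z_0$ are $s_1,\dots,s_m$. We have
$$s_{k+1}-s_k=(r_{k+1}-r_k)(r_{k+1}+r_k-2r_0\cos k\delta)+2r_0r_{k+1}\big(\cos k\delta-\cos(k+1)\delta\big).$$
Since $\rho-1\le(\frac12+o(1))\delta^2$, the first term has modulus at most $(2+o(1))\delta^2$. For $1\le k\le m-2$, the second is at least $(3-o(1))\delta^2$. So $s_1<\dots<s_{m-1}$.

If $r_m=\rho$, then $s_m>s_{m-1}$. If $r_m=1$, which holds for $m$ choices of $z_0$, then $s_m>s_{m-2}$. The only possible coincidence is then $s_m=s_{m-1}$, which means
$$\rho^2-1=2r_0(1-\rho\cos\delta).$$
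Here $r_0=1$ if $m$ is even and $r_0=\rho$ if $m$ is odd. The difference of the two sides is quadratic in $\rho$ and has opposite signs at $1$ and $1/\cos\delta$. So it has exactly one root between them. At that root $\Sigma=2m^2-m=\binom{2m}2$, and otherwise $\Sigma=2m^2$.

This proves Theorem 1 for large regular and alternating polygons.

**Removing the defects.** Take a sequence with $n\to\infty$ and $\Sigma(P)\le\binom n2$. By Theorem 2, there is a regular or alternating polygon $R$ such that $k_1=|R\setminus P|$ and $k_2=|P\setminus R|$ are $o(n)$. It remains to show that $k_1=k_2=0$ for large $n$.

Put $N=|R|$. Normalize $R$ to have centre $0$ and a vertex on the positive real axis. For each $a\in R$, the reflection $\sigma_a$ in the line $0a$ preserves $R$. In particular $D_R(a)\le N/2$.

*Deleting $R\setminus P$.* The deleted apexes cost at most $k_1N/2$. A remaining apex $a$ loses a distance only if both $b$ and $\sigma_ab$ are deleted for some $b$. Each ordered pair of deleted points, equal or not, arises in this way for at most two $a$. Hence
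$$\Sigma(P\cap R)\ge\binom N2-\frac{k_1N}2-2k_1^2 .$$

*Adding $P\setminus R$.* Let $q\in P\setminus R$. Then $q\ne0$, because $0$ is interior to $\operatorname{conv}P$. We claim that only $O(1)$ pairs $(a,b)\in R^2$ satisfy $|a-q|=|a-b|$.

If $|q|=|b|$, then $q\in\{b,\sigma_ab\}\subset R$, which is false. So write $a=rx$ and $b=r'xy$, where $x,y$ are roots of unity, $r$ and $r'$ are among the at most two radii of $R$, and $r'\ne|q|$. The equation becomes
$$|q|^2-r'^2-r(\bar qx+qx^{-1})+rr'(y+y^{-1})=0 .$$
A binomial factor would make the left side vanish identically on some $(x,y)=(x_0t^k,y_0t^l)$ with $x_0y_0\neq0$ and $(k,l)\ne(0,0)$. The extreme powers of $t$ force $|k|=|l|$. The constant term is then $|q|^2-r'^2\ne0$, a contradiction. So (F3) proves the claim.

Thus each $q$ gives a new distance at all but $O(1)$ apexes of $P\cap R$. Two added points give the same distance at no more than two apexes. Moreover, $D_P(q)\ge n/4-o(n)$, because at least $n/2-o(n)$ points of $P$ lie on a circle not centred at $q$. Therefore
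$$\Sigma(P)\ge\Sigma(P\cap R)+\big(\tfrac54-o(1)\big)k_2n .$$

Since $\binom n2-\binom N2=(k_2-k_1)(1+o(1))n$, we conclude that
$$\Sigma(P)-\binom n2\ge\big(\tfrac12-o(1)\big)k_1n+\big(\tfrac14-o(1)\big)k_2n .$$
The left side is at most $0$, so $k_1=k_2=0$ and $P=R$ for large $n$. This proves the inequality and its equality cases. Finally, $\Sigma(P)\ge\binom n2$ gives
$$\max_aD_P(a)\ge\lceil(n-1)/2\rceil=\lfloor n/2\rfloor.\qquad∎$$
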